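\documentclass[10pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\em Proof:}\ }
\newcommand{\qed}{~\rule{1.5mm}{3mm}\par\medskip}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bd}{\boldsymbol{\delta}}
\newcommand{\hH}{\hat{H}}
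\newcommand{\hO}{\hat{O}}
\newcommand{\hU}{\hat{U}}
\newcommand{\hA}{\hat{A}}
\newcommand{\hB}{\hat{B}}
\newcommand{\hD}{\hat{D}}
\newcommand{\hP}{\hat{P}}
\newcommand{\hR}{\hat{R}}
\newcommand{\hq}{\hat{q}}
\newcommand{\hk}{\hat{k}}
\newcommand{\hn}{\hat{n}}
\newcommand{\hc}{\hat{c}}
\newcommand{\Sz}{\hat{S}^{\rm z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\Large\bf Absence of a Spin Gap in the Hubbard and Heisenberg Models on the Honeycomb Lattice}

\begin{quotation}
\small\noindent
We prove that the half-filled Hubbard model on the honeycomb lattice has no spin gap for any repulsion $U\ge0$, and that the same is true of the antiferromagnetic Heisenberg model with $S=1/2$ or $S=1$.
For any $\alpha<1/9$, the spin gap on the $L\times L$ torus is below $L^{-\alpha}$ once $L$ is large.
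In the infinite system, the ground state energy density is not a smooth function of the staggered field at zero.
These models therefore have no spin-gapped phase of any kind, although no theorem of Lieb-Schultz-Mattis type applies to them.
The results follow from an index theorem for bipartite antiferromagnets in any dimension.
We show that a spin gap, together with the Lee-Yang theorem, lets one follow the phase of the expectation value of the twist operator all the way to the N\'eel product state.
This turns Tasaki's $\mathbb{Z}_2$ index into a vector that lies in a fixed translate of the Bravais lattice.
For the models above, that translate contains no rotation-invariant vector.
The theorem also covers the Hubbard model on the square, cubic, and diamond lattices.
\end{quotation}

\tableofcontents

\section{Introduction}

The half-filled Hubbard model on the honeycomb lattice is a basic model of a correlation-driven metal-insulator transition.
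It is a semimetal for weak repulsion, as was proved by Giuliani and Mastropietro \cite{GM}, and it is expected to have N\'eel order for strong repulsion.
In 2010, Meng, Lang, Wessel, Assaad, and Muramatsu \cite{Meng} reported Monte Carlo evidence for a spin liquid with a nonzero spin gap between the two regimes.
Later simulations \cite{SOY,AH} found no such phase.
To our knowledge, no theorem has decided the question.

The question has remained open even in the strong coupling limit, the antiferromagnetic Heisenberg model.
N\'eel order, which rules out a spin gap, is known on the honeycomb lattice for $S\ge3/2$ \cite{AKLT}, by the method of reflection positivity \cite{DLS,KLS}.
A computer-assisted proof of N\'eel order for $S=1/2$ on the square lattice has recently been given \cite{Chadha}.
We know of no corresponding result for $S=1/2$ or $S=1$ on the honeycomb lattice.

The usual way to exclude a gap without proving order is the Lieb-Schultz-Mattis (LSM) theorem \cite{LSM,AL} and its higher dimensional versions \cite{Oshikawa,Hastings,NSLSM}.
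It is of no use here.
The unit cell of the honeycomb lattice carries an integer spin, and fully symmetric short-range entangled wave functions have been constructed for both $S=1/2$ and $S=1$ \cite{Kim,JZ}.
Even where it applies, the LSM theorem allows a spin gap if there is valence-bond order or topological order.

Here we prove that these models have no spin gap (Corollary~\ref{c:honey}).
The proof treats all $U\ge0$ at once and uses no numerical input.

\medskip
Our starting point is the index theory of Tasaki \cite{Tasaki} for interacting chains, which builds on \cite{Resta,NT}.
It concerns the ground state expectation value
\begin{equation}
z=\langle\Psi,\hU\Psi\rangle
\end{equation}
of a slowly varying twist operator $\hU$.
A gap keeps $z$ away from zero, by the LSM variational estimate.
A $\mathbb{Z}_2$ symmetry makes $z$ real.
The sign of $z$ is then an index that cannot change under continuous deformations.
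It was noted in \cite{Tasaki} that this also works on cylinders with a fixed cross section.

A sign is too little information for the honeycomb lattice.
We therefore break the $\mathbb{Z}_2$ symmetry with a staggered field, and follow the phase of $z$ until the ground state has become the N\'eel product state.
The main work is to show that, if there is a spin gap at zero field, then the gap stays open along the whole path, on every long torus that we need.
This is where the Lee-Yang theorem enters.
The total change of the phase defines a vector $\bw$, and Tasaki's reality argument at the starting point quantizes it (Theorem~\ref{t:index}).
On the honeycomb lattice the result is
\begin{equation}
\bw\in2S\,\bd+\cL,
\label{e:intro}
\end{equation}
where $\cL$ is the Bravais lattice and $\bd$ is a bond vector.
On the other hand, the threefold rotation forces $\bw=0$.
The two conditions are incompatible unless $2S$ is a multiple of three.
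The signs of $z$ alone determine $\bw$ at best modulo $2\cL$, and modulo $2\cL$ there is no contradiction.

The role of $2S$ modulo three agrees with the Berry phase analysis of Haldane \cite{Haldane} and of Read and Sachdev \cite{RS}.
For free fermions, a closely related argument with winding numbers was given by Koshino, Morimoto, and Sato \cite{KMS}.
The Lee-Yang theorem for quantum spins is due to Asano \cite{Asano} and to Suzuki and Fisher \cite{SF}, and a version for interacting fermions was proved recently in \cite{RMZT}.
It was also shown recently that the Lee-Yang property of a spin system implies a gap proportional to the field \cite{RT,BGLW}.
That bound vanishes with the field.
What we add is the control of the gap down to zero field, its transfer from one torus to another, and the index.

\medskip
Section~\ref{s:models} defines the models.
Section~\ref{s:index} states the index theorem and derives the absence of a spin gap from it.
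The index theorem is proved in section~\ref{s:proofs}.
Section~\ref{s:other} mentions two further classes of models, and section~\ref{s:disc} discusses what remains open.

\section{The models and their spin gap}\label{s:models}

\subsection{Bipartite Heisenberg and Hubbard models}
Let $\cL\subset\R^d$ be a Bravais lattice with basis $\ba_1,\ldots,\ba_d$.
Let the unit cell $\cC\subset\R^d$ be a finite set of points that are distinct modulo $\cL$.
The sites are the points of $\cC+\cL$.
Each site has a sublattice sign $\ep_x=\pm1$, which is $\cL$-periodic and satisfies $\sum_{x\in\cC}\ep_x=0$.

We study the spin $S$ Heisenberg model
\begin{equation}
\hH=\sum_{\{x,y\}}J_{x,y}\,\hat{\boldsymbol{S}}_x\cdot\hat{\boldsymbol{S}}_y,\qquad J_{x,y}\ge0,
\end{equation}
and the Hubbard model
\begin{equation}
\hH=\sum_{x,y,\sigma}t_{x,y}\,\hc^\dagger_{x,\sigma}\hc_{y,\sigma}
+\sum_xU_x\,(\hn_{x,\up}-\tfrac12)(\hn_{x,\dn}-\tfrac12),\qquad t_{x,y}=t_{y,x}\in\R,\quad U_x\ge0.
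\end{equation}
The essential assumption is that $J_{x,y}$ and $t_{x,y}$ vanish when $\ep_x=\ep_y$.
We also assume that the couplings are $\cL$-periodic, have range at most $r_0$, and are bounded in absolute value by $J_0$.
The Hubbard model acts on the whole Fock space.
For this model we put $S=1/2$ and $\Sz_x=(\hn_{x,\up}-\hn_{x,\dn})/2$.

The charge that we twist is
\begin{equation}
\hq_x=\begin{cases}\Sz_x&\text{(Heisenberg)},\\ \hn_{x,\up}-\frac12&\text{(Hubbard)}.\end{cases}
\end{equation}
The choice for electrons is that of \cite{Tasaki}.
The total charge $\sum_x\hq_x$ is conserved, and $e^{2\pi i\hq_x}=(-1)^{2S}$ is a number.
The geometry enters our results through the vector
\begin{equation}
\bp=2S\sum_{x\in\cC}\ep_x\,x .
\end{equation}
Its class modulo $\cL$ does not depend on the choice of $\cC$.

\subsection{Tori and the spin gap}
A subgroup $\Gamma\subset\cL$ of finite index $V$ defines a periodic system with $V$ unit cells, which we call the torus $\Gamma$.
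Its {\em width}\/ is the minimum of $\max_i|n_i|$ over nonzero $\sum_in_i\ba_i\in\Gamma$.
We only consider widths much larger than $r_0$.
The torus $\Gamma_L=L\cL$ has width $L$.

\begin{definition}[spin gap]
Let $E_\Gamma^{(m)}$ be the lowest energy of $\hH$ on the torus $\Gamma$ among states with $\sum_x\Sz_x=m$.
For the Hubbard model we also require the number of electrons to equal the number of sites.
The spin gap is $\Delta_\Gamma=E^{(1)}_\Gamma-E^{(0)}_\Gamma\ge0$.
\end{definition}
This is the singlet-triplet gap studied in simulations.
A lower bound on it makes no assumption about singlet excitations, so it allows for valence-bond order and topological order.

\subsection{The staggered field}
Let
\begin{equation}
\hO=\sum_x\ep_x\Sz_x,\qquad \hH(h)=\hH-h\hO.
\end{equation}
The largest eigenvalue of $\hO$ is simple, and exceeds the next one by at least $1/2$.
Its eigenvector is the N\'eel product state, in which $\hq_x=\ep_xS$.
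For real $h$, let $f_\Gamma(h)$ be the ground state energy of $\hH(h)$ per unit cell, and let $f(h)=\lim_{L\up\infty}f_{\Gamma_L}(h)$.
The $\pi$-rotation $\hR$ of all spins about the x-axis shows that these functions are even.

\section{Index theory}\label{s:index}

Fix any $\alpha$ with $0<\alpha<(d+1)^{-2}$, and choose $\kappa$ and $\nu$ such that
\begin{equation}
(d+1)\alpha<\kappa,\qquad(d+1)\kappa<\nu<1.
\label{e:exp}
\end{equation}
Unless stated otherwise, constants may depend on these exponents, on the geometry, and on $S$, $r_0$, $J_0$, but on nothing else.
We consider two ways of saying that a model is a quantum paramagnet.
\begin{itemize}
\item[(A$_L$)] Some torus $\Gamma$ of width at least $L$ has $\Delta_\Gamma\ge L^{-\alpha}$.
\item[(B)] The function $f(h)$ is infinitely differentiable in a neighborhood of $h=0$.
\end{itemize}

\subsection{Main index theorem}
We connect the model to the N\'eel product state by the path
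\begin{equation}
\hH_s=(1-s)\hH-s\hO,\qquad s\in[0,1].
\end{equation}
Write $d\hH_s/ds=-\hH-\hO=\sum_x\hD_x$, where $\hD_x$ contains the on-site terms at $x$ and one half of every bond term that touches $x$.
Suppose that $\hH_s$ has a unique ground state on a torus $\Gamma$ of width at least $L$.
Let $\chi_s(x,y)$ be the derivative at $\lambda=0$ of the expectation value of $\hq_y$ in the ground state of $\hH_s+\lambda\hD_x$.
We define
\begin{equation}
\bj_\Gamma(s)=\sum_{x\in\cC}\ \sum_{y:\,|y-x|\le L^\nu}(y-x)\,\chi_s(x,y),\qquad
\bw_\Gamma=2\int_0^1\bj_\Gamma(s)\,ds,
\label{e:j}
\end{equation}
where $y$ runs over sites of the infinite lattice and is projected onto the torus in $\chi_s$.
Thus $\bj_\Gamma$ is the adiabatic current \cite{Thouless}, and $\bw_\Gamma$ is twice the polarization per unit cell that is pumped along the path.
We abbreviate $\bw_{\Gamma_L}$ to $\bw_L$.

\begin{theorem}\label{t:index}
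There is a constant $L_0$ such that, if $L\ge L_0$ and {\rm(A$_L$)} holds, then $\hH_s$ has a unique ground state on $\Gamma_L$ for every $s\in[0,1]$, and
\begin{equation}
\operatorname{dist}(\bw_L,\ \bp+\cL)\le1/L.
\label{e:quant}
\end{equation}
If {\rm(B)} holds, the same conclusions are valid for all sufficiently large $L$.
\end{theorem}

We take $L_0$ so large that only one point of $\bp+\cL$ can be this close to $\bw_L$.

\begin{definition}[index]
In the situation of Theorem~\ref{t:index}, the index $\mathrm{Ind}_L$ is the point of $\bp+\cL$ nearest to $\bw_L$.
\end{definition}

\begin{corollary}\label{c:inv}
Let $L\ge L_0$.
Then $\mathrm{Ind}_L$ is constant along any continuous path of models that satisfy {\rm(A$_L$)}.
\end{corollary}
\pf
The ground states that enter \eqref{e:j} are unique, so $\bw_L$ is continuous along the path.
By \eqref{e:quant} it cannot move from one point of $\bp+\cL$ to another.\qed

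\subsection{Simple examples}
Suppose that the nonzero bonds form a periodic dimer covering.
Then (A$_L$) holds for large $L$.
In a dimer $\{x,y\}$ with $\ep_x=1$, the expectation values of $(\hq_x,\hq_y)$ change from $(0,0)$ at $s=0$ to $(S,-S)$ at $s=1$, and their sum is always zero.
Hence
\begin{equation}
\mathrm{Ind}_L=2S\sum(x-y),
\end{equation}
where the sum is over the dimers of one unit cell.
In general one may think of the index as the total displacement of the valence bonds per unit cell.

On the honeycomb lattice, the three coverings by parallel dimers have three different indices.
By Corollary~\ref{c:inv}, the spin gap must close on every path of models in our class that joins two of them.
This holds for every $S$, including integer $S$, for which the three indices agree modulo $2\cL$.

\subsection{Absence of a spin gap}
By a {\em symmetry}\/ of the model we mean an isometry $x\mapsto Gx+v$ of $\R^d$ with $G\cL=\cL$ that permutes the sites and preserves the signs $\ep_x$ and the couplings.

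\begin{theorem}\label{t:nogap}
Assume that $\bp\notin\cL$, and that no nonzero vector is fixed by the linear parts $G$ of all symmetries.
Then there is a constant $L_1$ such that every torus $\Gamma$ of width $L\ge L_1$ satisfies
\begin{equation}
\Delta_\Gamma<L^{-\alpha}.
\end{equation}
Moreover, $f(h)$ is not infinitely differentiable in any neighborhood of $h=0$.
\end{theorem}
\pf
Suppose that (A$_L$) or (B) holds, with $L$ large.
Every symmetry acts on the torus $\Gamma_L$, commutes with $\hH_s$, and permutes the operators $\hD_x$ and $\hq_y$ as it permutes the sites.
Since the ground state is unique, $\chi_s$ is invariant.
The image of $\cC$ is again a unit cell, so \eqref{e:j} gives $G\bw_L=\bw_L$.
Thus $\bw_L=0$, which contradicts \eqref{e:quant} when $1/L<\operatorname{dist}(\bp,\cL)$.\qed

For the honeycomb lattice, $\cC$ consists of the two ends of a bond $\bd$, so that $\bp=\pm2S\bd$.
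An integer multiple $n\bd$ lies in $\cL$ only when three divides $n$.
The rotation by $2\pi/3$ about a site is a symmetry with no fixed vector.
We obtain our main result.

\begin{corollary}\label{c:honey}
Consider the nearest-neighbor Hubbard model on the honeycomb lattice with any $U\ge0$, or the nearest-neighbor antiferromagnetic Heisenberg model on this lattice with $2S$ not divisible by three.
For any $\alpha<1/9$ and all sufficiently large $L$, the spin gap on the $L\times L$ torus is less than $L^{-\alpha}$.
The energy density $f(h)$ is not smooth at $h=0$.
\end{corollary}

One may add further couplings between the two sublattices, as long as they respect the translations and the rotation.
Theorem~\ref{t:nogap} also applies, for every $U\ge0$, to the Hubbard model on the square and cubic lattices (use the inversion about a site) and on the diamond lattice (use the tetrahedral group).
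On the diamond lattice it applies to the Heisenberg model whenever $2S$ is not divisible by four.

\section{Proofs}\label{s:proofs}
It remains to prove Theorem~\ref{t:index}.
In section~\ref{s:LY} we show that the gap along the path is controlled by the Lee-Yang zeros near the origin.
In sections~\ref{s:singlet}--\ref{s:path} we show that (A$_L$) or (B) leaves almost no zeros there, on any torus of comparable width.
The twist operator then completes the proof in section~\ref{s:twist}.

The letters $C$ and $c$ denote positive constants.
We write $O(L^{-\infty})$ for a quantity bounded by $C_mL^{-m}$ for every $m$.
Under (B), constants may also depend on $f$.

\subsection{Lee-Yang zeros and the energy gap}\label{s:LY}
In this subsection the model lives on an arbitrary finite bipartite graph.
We often use Hurwitz's theorem: a locally uniform limit of holomorphic functions without zeros either has no zeros or vanishes identically.

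\begin{lemma}\label{l:LY}
Let $\tau_1,\ldots,\tau_n\ge0$.
If $\Re h_{x,i}>0$ for all $x$ and $i$, then
\begin{equation}
\Tr\prod_{i=1}^n\Bigl(e^{-\tau_i\hH}\exp\Bigl[\sum_xh_{x,i}\,\ep_x\Sz_x\Bigr]\Bigr)\ne0.
\end{equation}
\end{lemma}
We claim no novelty for this lemma; see \cite{Asano,SF,RMZT}.

\medskip\pf
The trace is positive when all fields vanish.
By Hurwitz's theorem it suffices to treat Trotter approximations, with an independent field at each site in each time slice.

The Suzuki-Fisher theorem \cite{SF} (restated in this form in \cite{RT}) says that such a Trotterized trace has no zeros for spin $1/2$ pair interactions $-\sum_{a={\rm x,y,z}}w^a\hat{S}^a_x\hat{S}^a_y$ with $w^{\rm z}\ge\max\{|w^{\rm x}|,|w^{\rm y}|\}$, when all the z-fields have positive real part.
The $S=1/2$ Heisenberg model takes this form after a $\pi$-rotation about the y-axis on the sublattice with $\ep_x=-1$.
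For general $S$, write each spin as a sum of $2S$ spins $1/2$, couple these by an isotropic ferromagnetic interaction, and let its strength tend to infinity.

For the Hubbard model put $\hat\sigma_{x,\up}=\ep_x(\hn_{x,\up}-\frac12)$ and $\hat\sigma_{x,\dn}=-\ep_x(\hn_{x,\dn}-\frac12)$.
Then $\ep_x\Sz_x=(\hat\sigma_{x,\up}+\hat\sigma_{x,\dn})/2$, and the interaction is $-U_x\hat\sigma_{x,\up}\hat\sigma_{x,\dn}$.
Give each $\hat\sigma_{x,\up}$ and $\hat\sigma_{x,\dn}$ its own field in each slice.
When all $U_x$ vanish, the trace is a nonzero factor times
\begin{equation}
\det\Bigl(1+\prod_ie^{-\tau_iT}e^{\ep h_i^\up}\Bigr)\det\Bigl(1+\prod_ie^{-\tau_iT}e^{-\ep h_i^\dn}\Bigr),
\end{equation}
where $T=(t_{x,y})$, and $\ep$, $h_i^\up$, $h_i^\dn$ are diagonal matrices.
Since $T\ep=-\ep T$, the matrix $e^{-\tau T}$ preserves the indefinite form $\langle v,\ep v\rangle$.
For $v\ne0$, the matrix $e^{\ep h_i^\up}$ strictly increases this form and $e^{-\ep h_i^\dn}$ strictly decreases it.
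So neither product has the eigenvalue $-1$, and the trace is nonzero.

Up to a nonzero factor, this trace is a multi-affine polynomial in the variables $\zeta=e^{-h}$, without zeros in the open unit polydisc.
Inserting $\exp[\tau U_x\hat\sigma_{x,\up}\hat\sigma_{x,\dn}]$ multiplies its coefficients by those of a ferromagnetic Ising bond, $1+\theta(\zeta+\zeta')+\zeta\zeta'$ with $0<\theta\le1$.
By Asano's contraction lemma \cite{Asano,Ruelle}, this operation creates no zeros in the polydisc.\qed

For complex $h$, order the eigenvalues $E_0(h),E_1(h),\ldots$ of $\hH(h)$ by increasing real part, with multiplicity, and let
\begin{equation}
P(h)=-\Re E_0(h),\qquad g(h)=\Re E_1(h)-\Re E_0(h).
\end{equation}
Both functions are continuous and even.
For real $h$, $g(h)$ is the energy gap in the whole Hilbert space.

\begin{lemma}\label{l:gap}
{\rm(i)} There is a positive measure $\rho$ on $(0,\infty)$ such that
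\begin{equation}
P(h)=P(0)+\int\log\bigl|1+h^2/t^2\bigr|\,d\rho(t)\qquad\text{for $\Re h\ne0$}.
\label{e:rep}
\end{equation}
{\rm(ii)} For all $h$, one has $g(h)\ge|\Re h|/2$.

\noindent
{\rm(iii)} For all real $h$ and all $r>0$,
\begin{equation}
g(h)\ge\frac{r}{6\pi}-2\eta(r),\qquad\eta(r)=\int_{(0,r]}\log(1+r^2/t^2)\,d\rho(t).
\label{e:eta}
\end{equation}
\end{lemma}
Part (ii) is a bound of the type found in \cite{RT,BGLW}.
We obtain it, together with (iii), by the superharmonicity method of \cite{PL,GRS}.

\medskip\pf
(i) The function $Z_\beta(h)=\Tr e^{-\beta\hH(h)}$ is even, entire, and of exponential type.
By Lemma~\ref{l:LY}, its zeros are purely imaginary.
Hadamard's theorem gives $Z_\beta(h)=Z_\beta(0)\prod_j(1+h^2/t_j^2)$ with $t_j>0$.
Thus $Q_\beta(u)=\beta^{-1}\log Z_\beta(\sqrt u)$ has the derivative $\int(u+t^2)^{-1}d\rho_\beta(t)$, where $\rho_\beta=\beta^{-1}\sum_j\delta_{t_j}$.

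By concavity, $Q'_\beta(1)\le Q_\beta(1)-Q_\beta(0)\le\|\hO\|$.
So the measures $(1+t^2)^{-1}d\rho_\beta$ have weak limit points on $[0,\infty]$ as $\beta\up\infty$.
Since $Q_\beta(u)\to P(\sqrt u)$ for $u\ge0$, the functions $Q_\beta$ converge locally uniformly on $\C\setminus(-\infty,0]$.
A limiting measure has no mass at $0$ or $\infty$, because $P(\sqrt u)$ is continuous at $u=0$ and is $O(\sqrt u)$ for large $u$.
The limit of $Q_\beta(u)$ is therefore $P(0)+\int\log(1+u/t^2)\,d\rho(t)$.
Finally, $Z_\beta(h)=\sum_je^{-\beta E_j(h)}$ implies $\limsup_\beta\beta^{-1}\log|Z_\beta(h)|=P(h)$, which proves \eqref{e:rep}.

(ii) The function $P_2(h)=-\Re\{E_0(h)+E_1(h)\}$ is the logarithm of the spectral radius of the second exterior power of $e^{-\hH(h)}$.
It is subharmonic on $\C$ by Vesentini's theorem \cite{Ransford}.
By (i), $g=2P-P_2$ is superharmonic for $\Re h>0$.

Since $h\hO$ is a normal matrix, the spectrum of $\hH(h)$ lies in the discs of radius $\|\hH\|$ about the eigenvalues of $-h\hO$.
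When $\Re h>4\|\hH\|$, the leftmost disc is disjoint from the others and contains exactly one eigenvalue.
Hence $g(h)-\Re h/2\ge-2\|\hH\|$ throughout the right half-plane.
This superharmonic function is bounded below, and is nonnegative on the imaginary axis.
By the extended minimum principle \cite{Ransford}, it is nonnegative.

(iii) By (ii) we may assume $0<|h|\le r/4$; the case $h=0$ follows by continuity.
Write \eqref{e:rep} as $P=P_{\rm near}+P_{\rm far}$, where $P_{\rm near}$ is the integral over $t\le r$.
Then $P_{\rm far}$ extends harmonically to the disc of radius $r$.
The function $\psi=2P_{\rm far}-P_2$ is superharmonic in this disc, and equals $g-2P_{\rm near}$ off the imaginary axis.
On the circle $|h'|=r/2$ it satisfies $\psi(h')\ge|\Re h'|/2-2\eta(r)$.
The mean of $|\Re h'|/2$ over the circle is $r/(2\pi)$, and the Poisson kernel at $h$ is at least $1/3$.
Therefore $\psi(h)\ge r/(6\pi)-2\eta(r)$.
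Since $P_{\rm near}(h)\ge0$ for real $h$, we have $g(h)\ge\psi(h)$.\qed

\subsection{From the spin gap to singlet excitations}\label{s:singlet}
The next lemma shows that singlet excitations which couple to the spins cannot lie below the spin gap.
It is analogous to Simon's theorem that the two-point function determines the mass gap \cite{Simon}.
In place of the FKG inequality we use the Rayleigh inequality for stable polynomials \cite{Branden}, whose short proof we include.

\begin{lemma}\label{l:singlet}
Let $\Gamma$ be a torus with $\Delta=\Delta_\Gamma>0$.
There is a subspace $\cH_0$, invariant under $\hH$ and all $\Sz_x$, that contains the ground state of $\hH(h)$ for every $h>0$.
On $\cH_0$, the lowest eigenvalue of $\hH$ is simple and the gap above it is at least $\Delta$.
\end{lemma}
\pf
For $h>0$ the ground state $\Psi_h$ of $\hH(h)$ is unique by Lemma~\ref{l:gap}~(ii).
It can be chosen real and continuous in $h$, and it tends to the N\'eel state as $h\up\infty$.
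So it lies in the sector with $\sum_x\Sz_x=0$ (and half filling).
Let $\Psi$ be a limit point of $\Psi_h$ as $h\dn0$.
It is a real ground state of $\hH$.
We subtract a constant so that $\hH\ge0$ and $\hH\Psi=0$.
In this sector, every state orthogonal to the singlets has energy at least $\Delta$.
Hence $\hR\Psi=\Psi$, and $\hH\ge\Delta$ on the part of the sector where $\hR=-1$.

Let $\cH_0$ be the smallest subspace that contains $\Psi$ and is invariant under $\hH$ and all $\Sz_x$.
Each $\Psi_h$ lies in $\cH_0$ or in its orthogonal complement.
Some $\Psi_h$ overlaps $\Psi$, so by continuity all of them lie in $\cH_0$.
For $\bh=(h_{x,i})$ define
\begin{equation}
\Phi(\bh)=\prod_{i=1}^n\Bigl(\exp\Bigl[\sum_xh_{x,i}\,\ep_x\Sz_x\Bigr]e^{-\hH}\Bigr)\Psi,\qquad
F_t(\bh,\bh')=\langle\Phi(\bar\bh),e^{-t\hH}\Phi(\bh')\rangle .
\end{equation}
We fix $n$ so large that the vectors $\Phi(\bh)$ span $\cH_0$.
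By analyticity they do so even when $\bh$ is restricted to a small cube $\mathcal{N}$ of purely imaginary vectors centered at $0$.

The entire function $F_t$ satisfies $F_t(0,0)=1$.
Up to constant factors, it is a limit of traces as in Lemma~\ref{l:LY}.
So it has no zeros when all the variables have positive real part.
It is even, because $\hR\Phi(\bh)=\Phi(-\bh)$.
It is real for real arguments, and hence also for imaginary arguments.
If $\mathcal{N}$ is small enough, then $F_t\ge1/2$ on $\mathcal{N}\times\mathcal{N}$ for all $t\ge0$, and its derivatives there are bounded uniformly in $t$.

Let $h$ be a component of $\bh$ and $h'$ a component of $\bh'$.
We claim that
\begin{equation}
Y(\bh,\bh'):=\partial_h\partial_{h'}\log F_t(\bh,\bh')\ge0\qquad\text{on $\mathcal{N}\times\mathcal{N}$}.
\label{e:ray}
\end{equation}
Since $F_t$ is even, it is a Laurent polynomial in $\zeta=e^{h/2}$ whose highest and lowest powers are $\zeta^m$ and $\zeta^{-m}$ for some $m$.
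Let the other variables have positive real part.
Then the top coefficient is nonzero by Hurwitz's theorem, and the $2m$ roots $\zeta_l$ of $\zeta^mF_t$ lie in the closed unit disc.
Therefore
\begin{equation}
\Re\,\partial_h\log F_t=\frac14\sum_{l=1}^{2m}\Re\,\frac{\zeta+\zeta_l}{\zeta-\zeta_l}\ge0\qquad\text{for $\Re h>0$}.
\end{equation}
By continuity, the left-hand side is nonnegative near $\mathcal{N}\times\mathcal{N}$ whenever all variables have nonnegative real part.
It vanishes on $\mathcal{N}\times\mathcal{N}$, where $F_t$ is real.
Moving $h'$ in the positive real direction gives \eqref{e:ray}.

The difference $F_t(\bh,\bh')-F_t(-\bh,\bh')$ involves only the components of $\Phi$ with $\hR=-1$.
As $t\up\infty$ on the fixed torus, it is $O(e^{-\Delta t})$ together with its derivatives.
Thus $Y(\bh,\bh')+Y(-\bh,\bh')=O(e^{-\Delta t})$.
Both terms are nonnegative, so each of them is $O(e^{-\Delta t})$.
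Integrating from the origin in $\bh$ and in $\bh'$, we find
\begin{equation}
F_t(\bh,\bh')-F_t(\bh,0)F_t(0,\bh')=O(e^{-\Delta t}).
\end{equation}
The left-hand side is a matrix element of $e^{-t\hH}-|\Psi\rangle\langle\Psi|$ between vectors of a spanning set of $\cH_0$.
The lemma follows.\qed

\subsection{Locality}\label{s:local}
By a {\em local operator at $x$}\/ we mean a self-adjoint operator that is even in the fermions, is supported within distance $r_0$ of $x$, and has norm at most $C$.
Let $\hH'$ be a Hamiltonian on a torus that is a sum of local operators, one at each site.
If $\hA$ and $\hB$ are local operators at sites a distance $r$ apart, the Lieb-Robinson bound \cite{LR,NS,HK} states that $\|[e^{it\hH'}\hA e^{-it\hH'},\hB]\|\le Ce^{v|t|-r}$, with constants $C$ and $v$ independent of the torus.

We use the quasi-adiabatic generator of \cite{HW,BMNS}.
Choose a real, odd, bounded function $W$ that decays faster than any power and satisfies $\int W(t)e^{iEt}dt=i/E$ for $|E|\ge1$.
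For $0<\gamma\le1$ let
\begin{equation}
\cK(\hA)=\int W(\gamma t)\,e^{it\hH'}\hA e^{-it\hH'}dt .
\end{equation}
Splitting the integral at $|t|=r/(2v)$, we get for every $m$
\begin{equation}
\|[\cK(\hA),\hB]\|\le C_m\,\gamma^{-1}(1+\gamma r)^{-m}.
\label{e:K}
\end{equation}
Suppose that $\hH'$ has a unique ground state $\Psi$ with gap at least $\gamma$, on a subspace that is invariant under $\hH'$ and $\hA$.
By first order perturbation theory, the derivative at $\lambda=0$ of the ground state of $\hH'+\lambda\hA$ on this subspace is $i\cK(\hA)\Psi$.
The derivative of the expectation value of $\hB$ is then
\begin{equation}
i\,\langle\Psi,[\hB,\cK(\hA)]\Psi\rangle .
\label{e:kubo}
\end{equation}

\begin{lemma}\label{l:resp}
Let $\hA_1,\ldots,\hA_k$ be local operators at sites $x_1,\ldots,x_k$, and let $\ell$ be the diameter of this set of sites.
Suppose that, on a subspace invariant under $\hH'$ and all $\hA_i$, the lowest eigenvalue of $\hH'$ is simple with gap at least $\gamma\in(0,1]$.
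Let $E(\lambda)$ be the lowest eigenvalue of $\hH'+\sum_i\lambda_i\hA_i$ on this subspace.
Then $u_k(\hA_1,\ldots,\hA_k):=\partial_1\cdots\partial_kE(0)$ satisfies, for every $m$,
\begin{equation}
|u_k(\hA_1,\ldots,\hA_k)|\le C_{k,m}\,\gamma^{1-k}(1+\gamma\ell)^{-m}.
\label{e:uk}
\end{equation}
\end{lemma}
\pf
On a polydisc $|\lambda_i|\le c_k\gamma$ the perturbation has norm at most $\gamma/4$.
There $E$ is analytic with $|E(\lambda)-E(0)|\le\gamma/4$, and for real $\lambda$ the gap is at least $\gamma/2$.
Cauchy's estimate settles the case $\ell=0$.

If $\ell>0$, split the indices into two nonempty groups $I$ and $J$ whose sites are at least $\ell/k$ apart, and let
\begin{equation}
X(\lambda)=E(\lambda_I,\lambda_J)-E(\lambda_I,0)-E(0,\lambda_J)+E(0,0).
\end{equation}
Then $u_k=\partial_1\cdots\partial_kX(0)$, and $|X|\le\gamma$ on the polydisc.
For real $\lambda$, $X$ is an integral of the derivatives $\partial_i\partial_jE$ with $i\in I$ and $j\in J$.
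By \eqref{e:kubo} and \eqref{e:K}, it satisfies $|X|\le C_{k,m}\gamma(1+\gamma\ell)^{-m}$.
Approximate $u_k$ by the difference quotient of $X$ with step $\delta\gamma$ in each variable, and bound the error by Cauchy's estimate.
This gives
\begin{equation}
|u_k|\le C_{k,m}\,\gamma^{1-k}\bigl\{\delta^{-k}(1+\gamma\ell)^{-m}+\delta\bigr\}.
\end{equation}
Take $\delta=\frac12c_k(1+\gamma\ell)^{-m/(k+1)}$.
Since $m$ is arbitrary, \eqref{e:uk} follows.\qed

Note that $u_1(\hA)$ is the ground state expectation value of $\hA$, and that $\chi_s(x,y)=u_2(\hD_x,\hq_y)$.

\begin{lemma}\label{l:two}
Let $\Gamma$ and $\Gamma'$ be tori of width at least $L$.
Then, uniformly in $h,s\in[L^{-\nu},1]$,
\begin{equation}
f_\Gamma(h)-f_{\Gamma'}(h)=O(L^{-\infty}),\qquad\bj_\Gamma(s)-\bj_{\Gamma'}(s)=O(L^{-\infty}).
\end{equation}
In particular, $f_\Gamma(h)-f(h)=O(L^{-\infty})$.
\end{lemma}
\pf
The quantities $f_\Gamma(h)$ and $\bj_\Gamma(s)$ are linear combinations of terms $u_1$ and $u_2$ for operators within distance $CL^\nu$ of the origin.
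The number of terms and their coefficients are bounded by a power of $L$.

Let $\Lambda$ be the union of the cells $\cC+\sum_in_i\ba_i$ with $|n_i|\le L/3$.
Multiply all bond terms between $\Lambda$ and its complement by $\xi\in[0,1]$.
For each $\xi$ the model is still bipartite, so its gap is at least $L^{-\nu}/2$ by Lemma~\ref{l:gap}~(ii).
At $\xi=0$, the terms $u_1$ and $u_2$ are those of the isolated system $\Lambda$, which is the same for both tori.
Their derivatives in $\xi$ are sums of $O(L^{d-1})$ terms $u_2$ or $u_3$ with $\ell\ge cL$.
Since $\nu<1$, these are $O(L^{-\infty})$ by Lemma~\ref{l:resp}.\qed

\subsection{The gap along the path}\label{s:path}
From now on we assume (A$_L$) or (B), with $L$ large.
An {\em $L$-torus}\/ is a torus generated by $L_1\ba_1,\ldots,L_d\ba_d$ with $L\le L_i\le L^{8d}$ for all $i$.

\begin{lemma}\label{l:path}
On every $L$-torus, and for every $s\in[0,1]$, the Hamiltonian $\hH_s$ has a unique ground state with gap at least $\gamma:=cL^{-\kappa}$.
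\end{lemma}
\pf
Put $r=L^{-\kappa}$ and $u=r^2$.
For a function $Q$ define
\begin{equation}
\cD_kQ=\Bigl|\sum_{i=0}^k(-1)^i\binom ki\,Q\bigl((i+1)u\bigr)\Bigr|.
\end{equation}
For a torus $\Gamma$ let $Q_\Gamma(u')=-f_\Gamma(\sqrt{u'})$, and let $\rho_\Gamma$ be the measure in \eqref{e:rep}.
By \eqref{e:rep},
\begin{equation}
\cD_kQ_\Gamma=\frac{(k-1)!}{V}\int d\rho_\Gamma(t)\int_{[0,u]^k}\frac{dv_1\cdots dv_k}{(u+v_1+\cdots+v_k+t^2)^k}.
\end{equation}
Consequently,
\begin{equation}
c_k\,\frac{\rho_\Gamma((0,r])}{V}\le\cD_kQ_\Gamma\le u^k\,\bigl|Q_\Gamma^{(k)}(0+)\bigr|.
\label{e:Dk}
\end{equation}

Under (A$_L$), let $\Gamma_*$ be the torus in that condition, and put $Q_*=Q_{\Gamma_*}$.
By Lemma~\ref{l:singlet}, $Vf_{\Gamma_*}(h)$ is the lowest eigenvalue of $\hH(h)$ on $\cH_0$, where the gap at $h=0$ is at least $L^{-\alpha}$.
Apply \eqref{e:uk} to the operators $\ep_x\Sz_x$ and sum over the sites.
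Each site after the first contributes a factor $CL^{\alpha d}$, so
\begin{equation}
\bigl|f^{(2k)}_{\Gamma_*}(0)\bigr|\le C_kL^{\alpha(d+1)(2k-1)}.
\end{equation}
With \eqref{e:Dk} this gives
\begin{equation}
\cD_kQ_*\le C_kL^{-2k\{\kappa-(d+1)\alpha\}}.
\label{e:Dstar}
\end{equation}
Under (B), put $Q_*(u')=-f(\sqrt{u'})$.
Since $f$ is smooth and even, $Q_*(u')$ is a polynomial of degree less than $k$ plus $O(u'^k)$.
Hence $\cD_kQ_*\le C_ku^k$, and \eqref{e:Dstar} holds again.

Now let $\Gamma$ be an $L$-torus.
Since $\kappa<\nu$, Lemma~\ref{l:two} shows that $\cD_kQ_\Gamma=\cD_kQ_*+O(L^{-\infty})$.
The exponent in \eqref{e:Dstar} is negative by \eqref{e:exp}, and $V\le L^{8d^2}$.
Choosing $k$ large, we get $\rho_\Gamma((0,r])\le L^{-2}$ from \eqref{e:Dk}.

For $0<\delta\le r$ we have $1+r^2/t^2\le(1+\delta^2/t^2)\,r^2/\delta^2$.
The quantity $\eta(r)$ in \eqref{e:eta} therefore satisfies
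\begin{equation}
\eta(r)\le P(\delta)-P(0)+2\rho_\Gamma((0,r])\log(r/\delta)\le CV\delta+2L^{-2}\log(r/\delta).
\end{equation}
With $\delta=L^{-8d^2-2}$ this is $O(L^{-2}\log L)$.
Lemma~\ref{l:gap}~(iii) now gives $g(h)\ge r/20$ for all real $h$.
For $s<1$ the gap of $\hH_s$ is $(1-s)\,g(s/(1-s))$.
This is at least $r/40$ for $s\le1/2$.
For $s\ge1/2$ the gap is at least $s/2$ by Lemma~\ref{l:gap}~(ii).\qed

\begin{lemma}\label{l:w}
For every $L$-torus $\Gamma$, one has $\bw_\Gamma=\bw_L+O(L^{-\infty})$.
\end{lemma}
\pf
Let $\boldsymbol{b}(s)=\bj_\Gamma(s)-\bj_{\Gamma_L}(s)$.
By Lemma~\ref{l:two}, it is $O(L^{-\infty})$ for $s\ge s_0:=L^{-\nu}$.
For smaller $s$ we extrapolate.
The $k$-th derivative of $\chi_s(x,y)$ in $s$ is $\sum_{x_1,\ldots,x_k}u_{k+2}(\hD_x,\hq_y,\hD_{x_1},\ldots,\hD_{x_k})$.
Lemmas~\ref{l:resp} and \ref{l:path} thus give $|\boldsymbol{b}^{(k)}|\le C_k\gamma^{-(d+1)(k+1)-1}$ on $[0,1]$.
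Taking the $k$-th finite difference with step $s_0$, we find for $s\le s_0$ that
\begin{equation}
|\boldsymbol{b}(s)|\le2^k\max_{[s_0,1]}|\boldsymbol{b}|+s_0^k\max_{[0,1]}|\boldsymbol{b}^{(k)}|
\le O(L^{-\infty})+C_kL^{2-k\{\nu-(d+1)\kappa\}}.
\end{equation}
Since $k$ is arbitrary, the lemma follows from \eqref{e:exp}.\qed

\subsection{The twist operator}\label{s:twist}
The uniqueness statement in Theorem~\ref{t:index} is contained in Lemma~\ref{l:path}.
We now prove \eqref{e:quant}.
Let $\varphi(x)$ be the first coordinate of $x\in\R^d$ in the basis $\ba_1,\ldots,\ba_d$.
Take the $L$-torus $\Gamma$ with
\begin{equation}
L_1=M:=L^{8d},\qquad L_2,\ldots,L_d\in\{L,L+1\},
\end{equation}
and let $A=L_2\cdots L_d$, so that $V=MA$.
We represent its sites by the points of $\cC+\sum_in_i\ba_i$ with $0\le n_i<L_i$, and define
\begin{equation}
\hU=\exp\Bigl[i\theta\sum_x\varphi(x)\,\hq_x\Bigr],\quad\theta=\frac{2\pi}M,\qquad z(s)=\langle\Psi_s,\hU\Psi_s\rangle .
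\end{equation}
Here $\Psi_s$ denotes the ground state of $\hH_s$.
A different choice of representatives changes $\hU$ only by a sign, because $e^{2\pi i\hq_x}=\pm1$.
Below we use $\gamma^{-(d+1)}\le CL$, which follows from \eqref{e:exp}.

\paragraph{The modulus}
Every term of $\hH_s$ conserves the total charge.
Thus each bond contributes $O(\theta^2)$ to $\hU\hH_s\hU^\dagger+\hU^\dagger\hH_s\hU-2\hH_s$, and the norm of this operator is at most $CA/M$.
Neither $\hU\Psi_s$ nor $\hU^\dagger\Psi_s$ has energy below that of $\Psi_s$, so each has excitation energy at most $CA/M$.
This is the LSM estimate.
With Lemma~\ref{l:path} it gives
\begin{equation}
\|\hU^\dagger\Psi_s-\overline{z(s)}\,\Psi_s\|^2=1-|z(s)|^2\le\frac{CA}{\gamma M}\le CL^{-7d}.
\label{e:mod}
\end{equation}

\paragraph{The two end points}
At $s=0$ the Hamiltonian has a unitary symmetry that sends each $\hq_x$ to $-\hq_x$.
It is $\hR$ for the Heisenberg model, and the particle-hole transformation $\hc_{x,\sigma}\mapsto\ep_x\hc^\dagger_{x,\sigma}$ for the Hubbard model.
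This symmetry exchanges $\hU$ and $\hU^\dagger$, and the ground state is unique.
As in \cite{Tasaki}, it follows that $z(0)$ is real.
By \eqref{e:mod},
\begin{equation}
z(0)=\pm1+O(L^{-7d}).
\label{e:z0}
\end{equation}
At $s=1$ the ground state is the N\'eel state.
Since $\sum_{x\in\cC}\ep_x=0$, every cell contributes the same amount to the exponent of $\hU$, and
\begin{equation}
z(1)=\exp[\,i\pi A\,\varphi(\bp)\,].
\label{e:z1}
\end{equation}

\paragraph{The phase}
Let $\hk_x=\cK(\hD_x)$, defined with $\hH'=\hH_s$ and the $\gamma$ of Lemma~\ref{l:path}.
With a suitable choice of phase, $d\Psi_s/ds=i\sum_x\hk_x\Psi_s$.
Hence
\begin{equation}
z'(s)=i\,\langle\Psi_s,\hU\hB\Psi_s\rangle,\qquad\hB=\sum_x(\hk_x-\hU^\dagger\hk_x\hU).
\label{e:dz}
\end{equation}
Let $\varphi_{x,y}$ be a representative of $\varphi(y)-\varphi(x)$ modulo $M$ with the least absolute value, and put $\hP_x=\sum_y\varphi_{x,y}\,\hq_y$.
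Since $\hk_x$ commutes with the total charge, $\hU^\dagger\hk_x\hU=e^{-i\theta\hP_x}\hk_xe^{i\theta\hP_x}$.

The operators $\hq_y$ commute with each other, so $\|[\hq_{y'},[\hq_y,\hk_x]]\|$ is bounded by a constant times the smaller of $\|[\hq_y,\hk_x]\|$ and $\|[\hq_{y'},\hk_x]\|$.
Summing \eqref{e:K} over the sites, we get
\begin{equation}
\|[\hP_x,\hk_x]\|\le C\gamma^{-(d+2)}\le CL^2,\qquad
\|[\hP_x,[\hP_x,\hk_x]]\|\le C\gamma^{-(2d+3)}\le CL^3 .
\end{equation}
Taylor's formula then gives
\begin{equation}
\hB=\theta\sum_xi[\hP_x,\hk_x]+O(AL^3/M),\qquad\|\hB\|\le CL^{d+1}.
\end{equation}
By \eqref{e:kubo}, the expectation value of $i[\hq_y,\hk_x]$ is $\chi_s(x,y)$.
By \eqref{e:K} and $\kappa<\nu$, the sites $y$ farther than $L^\nu$ from $x$ contribute $O(L^{-\infty})$.
Using translation invariance, we obtain
\begin{equation}
\langle\Psi_s,\hB\Psi_s\rangle=2\pi A\,\varphi(\bj_\Gamma(s))+O(L^{-5}).
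\end{equation}
By \eqref{e:mod}, replacing $\hU$ with $z(s)$ in the expectation value in \eqref{e:dz} costs at most $CL^{d+1-7d/2}\le CL^{-3/2}$.
Therefore
\begin{equation}
z'(s)=2\pi iA\,\varphi(\bj_\Gamma(s))\,z(s)+O(L^{-3/2}).
\end{equation}
Since $\bj_\Gamma(s)$ is real, this integrates to
\begin{equation}
z(1)=z(0)\exp[\,i\pi A\,\varphi(\bw_\Gamma)\,]+O(L^{-3/2}).
\label{e:int}
\end{equation}

\paragraph{Conclusion}
Combining \eqref{e:z0}, \eqref{e:z1}, \eqref{e:int}, and Lemma~\ref{l:w}, we see that
\begin{equation}
L_2\cdots L_d\,\varphi(\bp-\bw_L)\in\mathbb{Z}+O(L^{-3/2})
\end{equation}
for each of the $2^{d-1}$ choices of $L_2,\ldots,L_d$.
The alternating sum of $L_2\cdots L_d$ over these choices is $\pm1$.
Hence $\varphi(\bp-\bw_L)$ is itself within $O(L^{-3/2})$ of an integer.
The same argument applies to each of the $d$ coordinates.
This proves \eqref{e:quant} for large $L$, and with it Theorem~\ref{t:index}.\qed

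\section{Other models}\label{s:other}

\paragraph{The attractive Hubbard model}
The transformation $\hc_{x,\dn}\mapsto\ep_x\hc^\dagger_{x,\dn}$ preserves the hopping and reverses the sign of $U_x$.
It maps the spin gap to the energy needed to add one up electron and one down electron to the half-filled system.
Theorem~\ref{t:nogap} thus shows that this pair gap vanishes for every $U\le0$ on the honeycomb, square, cubic, and diamond lattices.

\paragraph{Mixed spins}
In the Heisenberg model, the spin $S_x$ may depend periodically on the site.
One then assumes $\sum_{x\in\cC}\ep_xS_x=0$, defines $\bp=2\sum_{x\in\cC}\ep_xS_x\,x$, and requires symmetries to preserve $S_x$.
The N\'eel state still has zero magnetization, \eqref{e:z1} still holds, and the proofs are unchanged.

\section{Discussion}\label{s:disc}
We have shown that a spin gap in a bipartite Heisenberg or Hubbard model gives rise to a vector-valued index, and that on the honeycomb lattice with $S=1/2$ or $S=1$ this index has no value compatible with the rotation symmetry.
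The quantization of the index comes from the two facts on which the theory of \cite{Tasaki} rests: the gap keeps the expectation value of the twist operator away from zero, and a symmetry makes it real.
The Lee-Yang theorem supplies a preferred gapped path to a product state, and it is this path that lifts a sign to an integer.

The obstruction is therefore a property of the Hamiltonian and not only of its symmetry.
This is why it does not conflict with the symmetric wave functions of \cite{Kim,JZ}.
Couplings within a sublattice that frustrate the N\'eel state fall outside our class, and we say nothing about models such as the one studied in \cite{Hu}.

Our results exclude a spin gap, but they do not identify the phase.
In particular, we have not proved N\'eel order.
This could not follow from an argument that holds for all $U\ge0$, since the weakly interacting model is a semimetal \cite{GM}.
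The exponent $\alpha$ is far from optimal, as the true spin gap should be at most of order $1/L$.
Finally, our statement about the infinite system concerns the energy density $f(h)$.
We have not treated the spectrum in the GNS representation of an arbitrary infinite volume ground state, and it would be interesting to extend the index to that setting.

\end{document}
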